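\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\counterwithin{equation}{subsection}
\counterwithout{subsection}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsp}{\mathfrak{sp}}
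\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Higher rationality of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue for $1$-rational singularities of the Ein--Lazarsfeld theorem: the theta divisor of a Hodge generic principally polarized abelian variety outside the Andreotti--Mayer locus is $1$-rational away from finitely many points. Consequently, for $2\le m<g/2$, its points of multiplicity at least $m$ form a set of dimension at most $g-2m-1$. This is one less than the bound conjectured by Schnell and Yang.
\end{abstract}

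\maketitle

\section{Introduction}

The ground field is $\C$, and $(A,\Theta)$ denotes a principally polarized abelian variety (ppav) of dimension $g$, with $\Theta$ symmetric. The two basic theorems on the singularities of $\Theta$ are bounds for its minimal exponent $\me$. Koll\'ar \cite{Ko} proved that $\me(\Theta)\ge1$. Ein and Lazarsfeld \cite{EL} proved that $\me(\Theta)>1$, meaning that $\Theta$ has rational singularities, as soon as the necessary condition $\dim\Sing(\Theta)\le g-3$ holds.

The next two conditions are $\me\ge2$ and $\me>2$. They say that the singularities are \emph{$1$-Du Bois} \cite{MOPW}, \cite{JKSY} and \emph{$1$-rational} \cite{FL}, \cite{MP4}, respectively. Along a subvariety $W\subseteq\Sing(\Theta)$ one has, by \cite{MP3},
\[
\me\le \frac{\codim_A W}{\mult_W(\Theta)}. \tag{$*$}
\]
So $1$-rationality fails on the Andreotti--Mayer locus $\{\dim\Sing(\Theta)\ge g-4\}$, which contains all Jacobians \cite{AM}. Our main result is a converse, up to finitely many points.

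We call $A$ \emph{Hodge generic} if the Hodge group of $H^1(A,\Q)$ is the full symplectic group. This holds for the very general member of any family with Zariski dense monodromy, and it implies that $A$ is simple.

\begin{intro-theorem}\label{thm:main}
Let $(A,\Theta)$ be a Hodge generic ppav with $\dim\Sing(\Theta)\le g-5$. Then $\Theta$ is $1$-rational outside a finite set.

If a point $x$ of this set is not $2$-torsion, then $g$ is even, and the germ $(\Theta,x)$ is analytically isomorphic to the cone over a $1$-rational hypersurface of degree $g/2$ in $\PP^{g-1}$.
\end{intro-theorem}

The main application concerns the loci $\Sigma_m(\Theta)=\{x\mid \mult_x(\Theta)\ge m\}$ for $m\ge2$. For irreducible $\Theta$, Casalaina-Martin \cite[Question 4.7]{Ca} asked whether
\[
\dim\Sigma_m(\Theta)\le g-2m+1.
\]
Schnell and Yang \cite[Conjecture 1.11]{SY} predict the bound $g-2m$, except on hyperelliptic Jacobians and on intermediate Jacobians of cubic threefolds.

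Musta\c t\u a and Popa \cite{MP1} proved the first bound for isolated singularities. Meng and Popa \cite{MeP} recently proved it in further cases, including $g\le6$, $m\le3$, and $\dim\Sing(\Theta)\le2$. They also derived it in general, together with the second bound away from one point, from the generic vanishing conjecture of \cite{PP}. Theorem \ref{thm:main} and $(*)$ give a stronger bound than either prediction.

\begin{intro-corollary}\label{cor:mumford}
If $(A,\Theta)$ is Hodge generic and $\dim\Sing(\Theta)\le g-5$, then
\[
\dim\Sigma_m(\Theta)\le g-2m-1\qquad\text{for all }\ 2\le m<g/2.
\]
\end{intro-corollary}

In other words, this inequality for $m=2$ implies it for all $m<g/2$. On Jacobians the bound $g-2m+1$ is Martens' theorem, and the corollary is in the spirit of Mumford's refinement of that theorem.

Two steps of the proof need weaker hypotheses. The first is the corresponding statement for the $1$-Du Bois condition, which removes the generic vanishing conjecture from the argument of \cite{MeP}.

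\begin{intro-theorem}\label{thm:DB}
If $(A,\Theta)$ is any ppav with $\dim\Sing(\Theta)\le g-4$, then $\Theta$ is $1$-Du Bois outside at most one point, which is $2$-torsion. Moreover, $\dim\Sigma_m(\Theta)\le g-2m+1$ on every indecomposable ppav.
\end{intro-theorem}

\begin{intro-theorem}\label{thm:class}
Let $A$ be simple, with $\dim\Sing(\Theta)\le g-4$. If the locus $X$ where $\Theta$ is not $1$-rational is infinite, then $X$ is Gorenstein of pure codimension $c$, its class is $2[\Theta]^c/c!$, and $\omega_X^{\otimes2}\simeq\O_X(4\Theta)$.
\end{intro-theorem}

Both theorems build on the work of Meng--Popa \cite{MeP} and Huang--Jiang \cite{HJ}. These authors use the symmetry of the Pontrjagin square of $\O_A(\Theta)$ to show that if $\I_X(2\Theta)$ satisfies $IT_0$, then $X$ is a $GV$-subscheme. The ideal that detects $1$-rationality need not satisfy $IT_0$, and Theorem \ref{thm:class} comes from following their argument when it does not.

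The new idea behind Theorem \ref{thm:main} is to use this failure of vanishing. As in the classical theory of the defect of nodal hypersurfaces, it produces an extra class in the intersection cohomology of $\Theta$. The hard Lefschetz theorem turns this class into vector fields tangent to $\Theta$, whose coefficients are second order theta functions. These behave like Euler fields along $X$, so $\Theta$ is a family of cones of degree $c/2$ over $X$. For $c\ge5$ the cones are GIT stable, by a theorem of Park \cite{Pa}. The normal bundle of $X$ is then projectively flat, which contradicts Riemann--Roch if $\dim X\ge2$. Curves need a separate argument.

\medskip
\noindent
{\bf Remarks.} (1) The finite set in Theorem \ref{thm:main} can be nonempty, as the intermediate Jacobian of a very general cubic threefold shows. We do not classify its $2$-torsion points. In particular we do not settle the part of the Schnell--Yang conjecture that concerns a single point of multiplicity $(g+1)/2$.

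\noindent
(2) We do not know whether Theorem \ref{thm:main} holds for all simple $A$. Simplicity suffices everywhere except in Proposition \ref{prop:fields}.

\section{Preliminaries}

\subsection{Notation and theta-duals}\label{scn:notation}
Put $L=\O_A(\Theta)$, $\theta=c_1(L)$, $\iota=(-1)_A$ and $\widehat A=\Pic^0(A)$. Let $\vartheta_a$ be a section defining $\Theta_a=\Theta+a$, and $\vartheta=\vartheta_0$. The space of invariant vector fields is $\ft$. We identify $A$ with $\widehat A$, and $\ft$ with $H^1(\O_A)$, by the polarization.

For $t\in A$ put $\sigma_t(x)=t-x$ and $\cL_t=L\otimes\sigma_t^*L$. The involution $\sigma_t$ acts on $\cL_t$ by exchanging the factors, and the words \emph{even} and \emph{odd} refer to this action. It is classical that all global sections of $\cL_t$ are even.

For a coherent sheaf $\mathcal F$ let $V^i(\mathcal F)=\{\beta\in\widehat A\mid H^i(\mathcal F\otimes\beta)\ne0\}$. The sheaf satisfies $IT_0$ if these sets are empty for $i>0$. A subscheme $Z$ is a \emph{$GV$-subscheme} if $\codim V^i(\I_Z\otimes L)\ge i$ for all $i$. The \emph{theta-dual} of a reduced subscheme is the set $V(Z)=\{a\mid Z\subseteq\Theta_a\}$.

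\begin{theorem}[\cite{PP}, \cite{Sch}, \cite{MeP}, \cite{HJ}]\label{thm:GV}
Let $Z$ be a nonempty proper closed subscheme of an indecomposable ppav. Then $\I_Z\otimes L^2$ satisfies $IT_0$ if and only if $Z$ is a $GV$-subscheme. In that case $Z$ and $V(Z)$ are integral and of minimal class, their dimensions add up to $g-1$, and $Z-V(Z)=\Theta$.
\end{theorem}

If $A$ is simple, then for all subvarieties $Y,Y'$ one has \cite[Corollary 2.7]{De}
\begin{equation}\label{eqn:sum}
\dim(Y+Y')=\min\{g,\dim Y+\dim Y'\}.
\end{equation}
In particular $\codim V(Y)\ge\dim Y+1$.

\subsection{Hodge ideals}\label{scn:ideals}
Assume that $\Theta$ is irreducible. Let $\M=\O_A(*\Theta)$, with its mixed Hodge module structure \cite{Sa2}, and let $\M'=W_{g+1}\M$. Thus $\M'$ is an extension of the intersection module $\mathrm{IC}_\Theta(-1)$ by $\O_A$. Since $\Theta$ has rational singularities, $F_0\M'=F_0\M=L$. Write
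\[
F_1\M=I_1(\Theta)\otimes L^2,\qquad F_1\M'=\J\otimes L^2 .
\]
Both ideals are invariant under $\iota$. The Hodge ideal $I_1(\Theta)$ is trivial exactly where $\me\ge2$ \cite[Corollary C]{MP3}, and $I_1(\Theta)\otimes L^2$ satisfies $IT_0$ \cite[Theorem 28.2]{MP1}. The weighted Hodge ideal $\J$ is trivial exactly where $\me>2$ \cite{Ol}.

\begin{lemma}\label{lem:J}
The ideal $\J$ is radical wherever $I_1(\Theta)$ is trivial. If $A$ is simple, then $V^i(\J\otimes L^2)$ is finite for all $i>0$.
\end{lemma}

\begin{proof}
Let $X$ be the zero-scheme of $\J$. Where $I_1(\Theta)$ is trivial, $L^2|_X$ is the lowest Hodge piece of $\M/\M'$. It is therefore also the lowest piece of the largest mixed Hodge submodule supported on $X$. By \cite[Lemme 3.2.6]{Sa1} it is annihilated by the radical of $\J$.

Now regard $\beta\in\widehat A$ as a unitary local system. For $i\ne0$, the group $\HH^i(A,\mathrm{IC}_\Theta\otimes\beta)$ vanishes outside a finite union of translates of proper abelian subvarieties of $\widehat A$ \cite{KW}, \cite{Sc}. If $A$ is simple, this is a finite set. By degeneration of the Hodge--de Rham spectral sequence (see \cite{PPS}), the same holds for the graded piece
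\[
\bigl[\Omega_A^{g-1}\otimes L|_\Theta\longrightarrow\Omega^g_A\otimes(\J\otimes L^2)/L\bigr]\otimes\beta
\]
of the de Rham complex, placed in degrees $-1$ and $0$. For nontrivial $\beta$, neither $L\otimes\beta$ nor $L|_\Theta\otimes\beta$ has higher cohomology, and the assertion follows.
\end{proof}

\subsection{Intersection cohomology}\label{scn:IH}
Let $\eta\in\widehat A$ satisfy $\eta^2\simeq\O_A$, and regard it also as a rational local system. Put
\[
H^k=\HH^k\bigl(A,\mathrm{DR}(\M'\otimes\eta)\bigr),\qquad \overline H^k=\mathit{IH}^{g-1+k}(\Theta,\eta)(-1).
\]
The Hodge structure $\overline H^k$ is polarizable of weight $g+1+k$, and its types $(p,q)$ satisfy $1\le p\le g$. For $k\ge0$, hard Lefschetz gives an isomorphism $\theta^k\colon\overline H^{-k}\to\overline H^k$. There is an exact sequence of mixed Hodge structures, compatible with the action of $H^\bullet(A)$:
\begin{equation}\label{eqn:gysin}
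\overline H^{k-1}\to H^{g+k}(A,\eta)\to H^k\to\overline H^k\to H^{g+k+1}(A,\eta).
\end{equation}
For $k\ge1$ the first map is onto. Indeed, its target vanishes if $\eta$ is nontrivial, and otherwise its image contains $\theta\cdot H^{g+k-2}(A)$. Hence $H^k\subseteq\overline H^k$ for $k\ge1$.

By strictness, $\gr_F^{g-j}H^k=\HH^k(K_j)$, where
\[
K_j=\bigl[\Omega_A^{g-j}\otimes\gr^F_0\M'\to\cdots\to\Omega_A^g\otimes\gr_j^F\M'\bigr]\otimes\eta
\]
is placed in degrees $-j,\dots,0$. Holomorphic forms act by wedge product, and $H^1(\O_A)$ acts by cup product. Since $\gr_0^F\M'=L$, we have
\begin{equation}\label{eqn:top}
F^gH^k=0\quad\text{and}\quad F^{g-1}H^k=H^k(\J\otimes L^2\otimes\eta)\qquad\text{for }k\ge1 .
\end{equation}

\section{Subschemes of minimal and twice minimal class}

\subsection{Symmetric $GV$-subschemes}
The subschemes defined by Hodge ideals are symmetric, and for these an intersection computation can replace the generic vanishing conjecture.

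\begin{proposition}\label{prop:sym}
If an indecomposable ppav contains a $GV$-subscheme $Z=-Z$ of dimension $1\le d\le g-2$, then $\dim\Sing(\Theta)\ge g-3$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:GV}, $W=V(Z)$ is a symmetric subvariety of dimension $e=g-1-d$, with $Z+W=\Theta$. Let $\theta_1,\theta_2,\theta_3$ be the pullbacks of $\theta$ to $A\times A$ by the two projections and by addition.

Pull back the linear system defining the Gauss map of $\Theta$ to the normalization of $Z\times W$, and split a general member into its fixed and moving parts. In the homology of $Z\times W$ this gives
\[
\theta_3\cap[Z\times W]=[B]+[D],
\]
where addition maps $B$ into $\Sing(\Theta)$. For general $(z,w)$, the tangent hyperplanes to $\Theta$ at $z+w$ and at $z-w$ are both equal to $T_zZ+T_wW$. Therefore $D$ is invariant under $\mathrm{id}\times\iota$. Its class in $A\times A$ then has no component in $H_{2d-1}\otimes H_{2e-1}$, and so has the form
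\[
[D]=D_1\times[W]+[Z]\times D_2,\qquad D_1\in H_{2d-2}(A),\quad D_2\in H_{2e-2}(A).
\]

The classes $[Z]$, $[W]$ and $\theta_i$ are invariant under the symplectic group, acting diagonally. When integrating polynomials in the $\theta_i$, we may therefore replace $D_1$ and $D_2$ by their invariant parts $x\theta\cap[Z]$ and $y\theta\cap[W]$. Suppose that $\dim\Sing(\Theta)\le g-4$. Then $\theta_3^{g-3}$ vanishes on $B$, so $(-x,-y,1)$ lies in the kernel of the matrix
\[
\Bigl(\int_{A\times A}\theta_1^{g-d}\theta_2^{g-e}\theta_3^{g-3}\cdot\theta_i\theta_j\Bigr)_{1\le i,j\le3}.
\]

Its entries are determined by the identity
\[
\int_{A\times A}\exp(u_1\theta_1+u_2\theta_2+u_3\theta_3)=(u_1u_2+u_2u_3+u_3u_1)^g.
\]
Put $(k_1,k_2,k_3)=(d,e,3)$, and divide the $i$-th row and the $i$-th column by $k_i(g+1-k_i)$. Up to a common positive factor, the off-diagonal entries become $1$, and the diagonal entries become $1-\epsilon_i$, where
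\[
\epsilon_i=\frac{g+2-2k_i}{k_i(g+1-k_i)}.
\]
The determinant of this matrix is
\[
\epsilon_1\epsilon_2+\epsilon_2\epsilon_3+\epsilon_3\epsilon_1-\epsilon_1\epsilon_2\epsilon_3=\frac{2g}{(g-2)(d+2)(e+2)}\ne0,
\]
a contradiction.
\end{proof}

\subsection{Finite cohomological support loci}
We now allow $IT_0$ to fail at finitely many points. Step 1 below adapts the Pontrjagin product argument of \cite{MeP}.

\begin{theorem}\label{thm:structure}
Let $A$ be simple, and let $X\subset A$ be a closed subscheme of dimension $1\le d\le g-2$ which is reduced outside a finite set. Put $c=g-d$, and assume that $V^i(\I_X\otimes L^2)$ is finite for all $i>0$.

Then $X$ is reduced and Cohen--Macaulay of pure dimension $d$, and $\widehat A\to\Pic(X)$ is injective. If $X$ is not a $GV$-subscheme, then for some $t\in A$:
\begin{enumerate}
\item $\sigma_t(X)=X$ and $\omega_X\simeq\cL_t|_X$;
\item the odd part of $H^0(X,\cL_t)$ has dimension at most $\binom gd$;
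\item $\ch(L|_X)=2\sum_{j\ge0}\theta^{c+2j}/(c+2j)!$;
\item $\dim V(X)\ge c-2$, and $h^0(\O_X(\Theta_a))=1$ for $a\notin V(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M=\O_A(\Theta_a)$, and let $\mu\colon A\times A\to A$ be the addition map. Consider the triangle $C\to E\to R\to C[1]$, where
\[
C=\R\mu_*\bigl((\I_X\otimes M)\boxtimes M\bigr),\quad E=\mu_*(M\boxtimes M),\quad R=\R\mu_*(M|_X\boxtimes M).
\]
On the fiber $\mu^{-1}(t)\simeq A$, the bundle $M\boxtimes M$ restricts to $\cL_t$. Hence the exchange of factors acts trivially on the vector bundle $E$. For the same reason, $\cH^j(C)$ has finite length for $j\ge1$ and vanishes for $j>d+1$. Put $\cT=\cH^{d+1}(C)=\cH^d(R)$.

\smallskip
\emph{Step 1. If $\Theta_a$ does not contain some $d$-dimensional component $X_0$ of $X$, then $H^i(\I_X\otimes M)=0$ for $i\ne d+1$.}

Take a general point $p\in X_0$, and let $\mathcal F$ be the translate of $\I_X\otimes M$ by $p$. Restriction to $A\times\{p\}$ gives a morphism $\rho\colon C\to\mathcal F$. Since $\vartheta_a(p)\ne0$, the K\"unneth formula shows that $\rho$ is an isomorphism on hypercohomology.

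Local sections of $\cH^0(C)\subseteq E$ vanish on $X\times A$. Being symmetric, they also vanish on $A\times X$, so $\rho$ is zero on $\cH^0(C)$.

Let $t$ lie in the support of some $\cH^j(C)$ with $j\ge1$. As $p$ is general, $t-p$ either lies outside $X$, or is a smooth point of a $d$-dimensional component. In both cases $\mathcal F$ has depth at least $d+1$ at $t$. Thus $\Ext^j(\cH^j(C),\mathcal F)=0$ for $1\le j\le d$. It follows that $\rho$ factors through $\cT[-d-1]$, which proves the claim.

\smallskip
\emph{Step 2. Depth.}
The Fourier--Mukai transform $G$ of $\I_X\otimes L$ is locally a complex of vector bundles in degrees $0,\dots,d+1$. By Step 1, its cohomology in degrees $\le d$ is supported on $V(X_0)$, which has codimension at least $d+1$. The acyclicity lemma gives $G=\cE[-d-1]$ for a sheaf $\cE$.

If $N$ is an ample line bundle, then $N^{-1}$ is the transform of a vector bundle $\mathcal V$ placed in degree $0$. Therefore
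\[
H^i(A,\I_X\otimes L\otimes N^{-1})=\HH^i(\widehat A,G\otimes\mathcal V)=0\qquad\text{for }i\le d.
\]
Taking $N=L^{n+1}$ with $n\gg0$, we get $H^i(X,L^{-n})=0$ for $i<d$. So $X$ is Cohen--Macaulay of pure dimension, hence reduced. Taking $N=L\otimes\beta$, we get
\begin{equation}\label{eqn:homog}
H^0(A,\mathcal U)\simeq H^0(X,\mathcal U)
\end{equation}
whenever $\mathcal U$ is an iterated extension of elements of $\widehat A$. In particular $\widehat A\to\Pic(X)$ is injective.

Step 1 now applies to every $a\notin V(X)$, and gives $h^0(M|_X)=1$. Outside $V(X)$ the sheaf $\cE$ is locally free, with fibers $H^d(M|_X)$. If its rank is zero, then $X$ is a $GV$-subscheme. From now on we assume that its rank is positive.

We record one more consequence of \eqref{eqn:homog}:
\begin{equation}\label{eqn:diff}
\parbox{0.8\textwidth}{if $\beta\in\widehat A$ and $D\colon M\otimes\beta\to M|_X$ is a nonzero differential operator, then $\beta$ is trivial and $D$ is a multiple of the restriction map.}
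\end{equation}
Indeed, the operators $M\otimes\beta\to M$ of bounded order form an iterated extension of copies of $\beta^{-1}$. So $D$ extends to $A$, and $\beta$ is trivial. The only global differential operators on an ample line bundle on $A$ are the constants.

\smallskip
\emph{Step 3. A factorization.}
Fix $a\notin V(X)$. Put $Y=X\times X$, $\cN=(M\boxtimes M)|_Y$ and $Y_t=Y\cap\mu^{-1}(t)$. Let $\Delta\colon R\to\R\mu_*\cN$ be restriction, followed by the identity minus the exchange of factors. It vanishes on $E$, so it factors through $C[1]$.

The scheme $Y$ is Cohen--Macaulay and $Y_t$ has codimension at least $d$. Hence the local cohomology of $\R\mu_*\cN$ at any point vanishes in degrees $<d$. There are therefore no nonzero maps to $\R\mu_*\cN$ from $\tau_{<d}(C[1])$, and $\Delta$ factors as
\begin{equation}\label{eqn:factor}
R\longrightarrow\cT[-d]\longrightarrow\R\mu_*\cN .
\end{equation}
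In degree $d$ we obtain maps
\[
H^d(M|_X)\xrightarrow{\ \pi\ }H^0(\cT)\longrightarrow\bigoplus_tH^d_{Y_t}(Y,\cN)\longrightarrow H^d(Y,\cN),
\]
with composition $e\mapsto e\boxtimes\vartheta_a-\vartheta_a\boxtimes e$. In particular $\pi$ is injective.

\smallskip
\emph{Step 4. The dualizing sheaf.}
Choose $e\in H^d(M|_X)$ and $\psi\in H^0(\omega_X\otimes M^{-1})$ with $\langle\psi,e\rangle=1$. Let $s_t\in H^d_{Y_t}(Y,\cN)$ be the components of the image of $e$. Multiplication by $s_t$, followed by the trace for the second projection, defines a map of sheaves
\[
\chi_t\colon\sigma_t^*(\omega_X\otimes M^{-1})\longrightarrow M|_X .
\]
It is a differential operator, because $s_t$ is killed by a power of the ideal of $\mu^{-1}(t)$. By Step 3,
\[
\sum\nolimits_t\chi_t(\sigma_t^*\psi)=\vartheta_a|_X\ne0 .
\]

By base change in top degree, the stalk $\cT_t$ is $H^d(X,M\otimes P^n(\sigma_t^*M))$ for $n\gg0$, where $P^n$ denotes principal parts. The map $\pi$ is multiplication by the jets of the sections $\sigma_t^*\vartheta_a$. By Serre duality, $\cT_t^*$ is the space of differential operators $\sigma_t^*M\to\omega_X\otimes M^{-1}$. Since $\pi$ is injective, there are such operators $\varphi_t$ with
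\[
\psi=\sum\nolimits_t\varphi_t(\sigma_t^*\vartheta_a).
\]

It follows that some composition $\chi_t\circ\sigma_t^*\varphi_{t'}$ is nonzero. By \eqref{eqn:diff} we have $t=t'$, and this composition is a multiple of the restriction map. So $\chi_t$ is surjective, which forces $\sigma_t(X)=X$.

At each generic point of $X$ the principal symbols of the two operators multiply, so both have order zero there. As $X$ is reduced, $\chi_t$ is $\O_X$-linear. Its source is torsion free of rank one, so it is an isomorphism. This proves (1). Applying \eqref{eqn:diff} again to the description of $\cT^*$, we find $\cT\simeq\C_t$.

\smallskip
\emph{Step 5. Proof of (2), (3) and (4).}
Take the derived fiber of \eqref{eqn:factor} at $t$, and then restrict to $Y_t\simeq X$. In degree $0$, this shows that the endomorphism $1-\sigma_t^*$ of $H^0(X,\cL_t)$ factors through $\Tor_d^{\O_A}(\C_t,\C_t)$. The latter has dimension $\binom gd$, which gives (2).

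Let $Q$ be the Fourier--Mukai transform of $L|_X$. There is a triangle $\widehat L\to Q\to\cE[-d]$, with $\widehat L$ a line bundle of class $-\theta$. By duality and (1), $\cE^\vee$ is, up to $\iota$, the degree zero part of the transform of $\sigma_t^*L|_X$. By Step 2 this is again a line bundle of class $-\theta$. So outside $V(X)$ the sheaf $\cE$ agrees with a line bundle of class $\theta$, and
\[
\ch(Q)=\exp(-\theta)+(-1)^d\exp(\theta)+\zeta,
\]
where $\zeta$ is the class of a cycle supported on $V(X)$.

The class $\zeta$ vanishes in codimension $\le d$. The cohomological transform maps $H^{2g-2j}(A)$ isomorphically to $H^{2j}(\widehat A)$, and sends $\theta^{g-j}/(g-j)!$ to $(-\theta)^j/j!$. This gives (3). Finally $\ch_{d+2}(Q)=0$ because $\dim X=d$. Hence $\zeta$ is nonzero in codimension $d+2$, which gives (4).
\end{proof}

\begin{lemma}\label{lem:lci}
In Theorem \ref{thm:structure}, assume that $X$ is not a $GV$-subscheme and that $\dim\Sing(\Theta)\le g-5$. Then $X$ is a local complete intersection outside a closed set of dimension at most $d-3$.
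\end{lemma}

\begin{proof}
Choose a subvariety $W\subseteq V(X)$ of dimension $c-2$. By \eqref{eqn:sum}, the set of $q\in X$ with $q-W\subseteq\Sing(\Theta)$ has dimension at most $d-3$.

Let $q$ be any other point of $X$. The Gauss map of $\Theta$ is generically finite on $q-W$, since a nonzero invariant $1$-form cannot vanish on a curve in a simple abelian variety. For $b\in W$ we have $X-b\subseteq\Theta$, so the tangent hyperplanes in question all contain the Zariski tangent space $T_qX$. Hence $c-2\le g-1-\dim T_qX$, that is, $\dim T_qX\le d+1$. Thus $X$ has at worst a hypersurface singularity at $q$.
\end{proof}

\section{Singularities of theta divisors}

From now on $X$ is the zero-scheme of $\J$. We put $d=\dim X$ and $c=g-d$.

\subsection{Proof of Theorems \ref{thm:DB} and \ref{thm:class}}\label{scn:CD}
Assume that $\dim\Sing(\Theta)\le g-4$. If the zero-scheme of $I_1(\Theta)$ is nonempty, it is a symmetric integral $GV$-subscheme by Theorem \ref{thm:GV}. By Proposition \ref{prop:sym} it is a single reduced point, necessarily $2$-torsion.

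If $m\ge3$, a component of $\Sigma_m(\Theta)$ of codimension at most $2m-2$ would force $I_1(\Theta)$ to vanish to order two along it \cite[Theorem E]{MP1}. So there is no such component. The remaining indecomposable ppavs have $\dim\Sing(\Theta)=g-3$. They are hyperelliptic Jacobians by \cite{MeP}, \cite{HJ}, which use \cite{Ch}, and Martens' theorem applies. This proves Theorem \ref{thm:DB}. Only its first assertion is used below.

Now assume also that $A$ is simple and $d\ge1$. By Lemma \ref{lem:J} and Theorem \ref{thm:DB}, Theorem \ref{thm:structure} applies to $X$. By Proposition \ref{prop:sym}, $X$ is not a $GV$-subscheme. So (1)--(4) of that theorem hold. Write $\cL_t=L^2\otimes\eta$. Since $\iota^*\omega_X\simeq\omega_X$, the bundle $\eta^2$ is trivial on $X$, hence on $A$. Thus $2t=0$, and Theorem \ref{thm:class} follows. \qed

\subsection{Vector fields from hard Lefschetz}
Let $\eta^2\simeq\O_A$ and $\cL=L^2\otimes\eta$, and use the notation of \S\ref{scn:IH}. For $s\in H^0(\J\otimes\cL)$ and $a\in\ft$, the derivative $\partial_as$ is a well defined section of $\cL|_X$. Let
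\[
\delta\colon H^0(X,\cL)\to H^1(\J\otimes\cL)
\]
be the connecting map. The derivatives of $s$ in two trivializations differ by $s\,\partial_a\log g_{ij}$, where $g_{ij}$ is the transition function. So, up to a fixed nonzero constant,
\begin{equation}\label{eqn:cup}
\delta(\partial_as)=a\cup s,
\end{equation}
where on the right $a$ is viewed in $H^1(\O_A)$.

\begin{proposition}\label{prop:fields}
Let $A$ be Hodge generic and $0\le d\le g-5$. Let $w\in H^{d+1}(\J\otimes\cL)$ be a nonzero class spanning $F^{g-1}U$, for some rational Hodge substructure $U\subseteq H^{d+1}$.

Then for each $\omega\in\bigwedge^d\ft^*$ there is a twisted vector field $v\in\ft\otimes H^0(\J\otimes\cL)$, tangent to $\Theta$, such that
\[
\gamma\cup\delta\bigl(\partial_a\,\xi(v)\bigr)=\langle a\ctr(\xi\wedge\omega),\gamma\rangle\,w
\]
for all $a\in\ft$, $\xi\in\ft^*$ and $\gamma\in H^d(\O_A)=\bigwedge^d\ft$.
\end{proposition}

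\begin{proof}
The complexified Lie algebra of the Hodge group of $H^1(A)\oplus\bigoplus_k\overline H^k$ is reductive, and surjects onto $\fsp=\fsp_{2g}$. It therefore splits as $\fsp\oplus\mathfrak g'$, with $\mathfrak g'$ acting trivially on $H^1(A)$. Cup products and Gysin maps are equivariant. The element which acts on classes of type $(p,q)$ by $(p-q)/2$ splits accordingly as $h+h'$.

We first show that $w$ is $\fsp$-invariant. It spans the top eigenspace of $h+h'$ on $U_\C$, hence on one irreducible summand $V_\lambda\otimes U'$. The top $h$-eigenspace of $V_\lambda$ is the irreducible $\mathfrak{gl}_g$-module of highest weight $\lambda$. As it is a line, $\lambda=(k,\dots,k)$. Then $h$ has the eigenvalues $\pm kg/2$ on $V_\lambda$, so $U$ contains two types whose indices $p$ differ by $kg$. Since $1\le p\le g$, we get $k=0$.

By hard Lefschetz, $w=\theta^{d+1}u$ for a unique $u\in\overline H^{-d-1}$. This class is $\fsp$-invariant, of type $(c-2,2)$. Its Gysin image in $H^c(A,\eta)$ is zero. This is clear if $\eta$ is nontrivial. Otherwise the image is a multiple of a power of $\theta$, and vanishes because $c\ne4$. By \eqref{eqn:gysin}, the class of $u$ in $\gr_F^{c-2}$ lifts to some $\tilde u\in\HH^{-d-1}(K_{d+2})$.

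Multiplication by $u$ is an $\fsp$-equivariant map $H^{2d+2}(A,\C)\to H^{d+1}$. By \eqref{eqn:top}, it kills all classes of type $(p,q)$ with $p>q$. Each nontrivial irreducible summand of $H^{2d+2}(A,\C)$ contains a nonzero class of such a type. Hence the map factors through the projection onto the invariant line:
\begin{equation}\label{eqn:scalar}
\phi\cdot u=\frac1{g!}\Bigl(\int_A\phi\cdot\theta^{c-1}\Bigr)w\qquad\text{for }\phi\in H^{2d+2}(A,\C).
\end{equation}

Consider $\omega\wedge\tilde u\in\HH^{-1}(K_2)$. Since $L\otimes\eta$ has no higher cohomology, this class is represented by a global section of $\Omega_A^{g-1}\otimes F_1\M'\otimes\eta$ whose differential lies in $\Omega_A^g\otimes F_1\M'\otimes\eta$. Identify $\Omega^{g-1}_A$ with the tangent bundle, and write this section as $v/\vartheta^2$, with $v\in\ft\otimes H^0(\J\otimes\cL)$. Its divergence has at most a double pole. So $\vartheta$ divides $v(\vartheta)$, and $v$ is tangent to $\Theta$.

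The class $\xi\wedge\omega\wedge\tilde u\in\HH^0(K_1)$ is represented by $\pm\xi(v)$. Take its cup product with $a\wedge\gamma\in H^{d+1}(\O_A)$, and apply \eqref{eqn:cup} and \eqref{eqn:scalar}. Integration against $\theta^{c-1}$ is a nonzero multiple of the natural pairing between $\bigwedge^{d+1}\ft^*$ and $\bigwedge^{d+1}\ft$. We obtain the stated formula after rescaling $v$.
\end{proof}

\subsection{Transversal singularities}
Assume the hypotheses of Theorem \ref{thm:main}, with $X\ne\emptyset$, so that $c\ge5$. If $d\ge1$, let $t$ be as in \S\ref{scn:CD}. If $d=0$, let $t=0$. Put $\sigma=\sigma_t$ and $\cL=\cL_t$.

\begin{proposition}\label{prop:cone}
Let $p$ be a general point of a component of $X$ if $d\ge1$, or a point of $X$ which is not $2$-torsion if $d=0$. Then:
\begin{enumerate}
\item near $p$, the divisor $\Theta$ is analytically isomorphic to its normal cone along $X$;
\item the fiber of the normal cone at $p$ is the cone over a $1$-rational, GIT stable hypersurface of degree $c/2$ in $\PP^{c-1}$;
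\item if $d\ge1$, then $\bigwedge^d\ft^*$ maps isomorphically onto an eigenspace of $\sigma$ in $H^0(\omega_X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $\partial_as$ is odd for every $s\in H^0(\J\otimes\cL)$, since $s$ is even. We first construct, near $p$, a vector field $\nu$ tangent to $\Theta$ and vanishing on $X$, such that
\begin{equation}\label{eqn:euler}
\nu(y)\equiv y\pmod{\J^2}\qquad\text{for all }y\in\J .
\end{equation}

\smallskip
\emph{The case $d\ge1$.}
Here $H^{d+1}(\J\otimes\cL)\simeq H^d(\omega_X)$ is a line, since $X$ is connected by \eqref{eqn:homog}. So Proposition \ref{prop:fields} applies with $U=H^{d+1}$.

For $\omega\in\bigwedge^d\ft^*$, let $\omega|_X$ be its image in $H^0(\omega_X)\simeq H^0(X,\cL)$. As $[X]$ is a multiple of $\theta^c$, we can normalize $w$ so that $\gamma\cup\delta(\omega|_X)=\langle\omega,\gamma\rangle w$ for all $\gamma\in H^d(\O_A)$. In particular $\omega\mapsto\omega|_X$ is injective.

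The isomorphism $\omega_X\simeq\cL|_X$ is unique up to a scalar, so it commutes with $\sigma$ up to sign. Thus the sections $\omega|_X$ all have the same parity. The pairing with $H^d(\O_A)$ is $\sigma$-equivariant, so it vanishes on one of the two eigenspaces in $H^0(X,\cL)$. By Proposition \ref{prop:fields} it does not vanish on the odd one. Hence the sections $\omega|_X$ are odd. By Theorem \ref{thm:structure}(2) there are no other odd sections, which proves (3).

An odd section is therefore determined by its pairing with $H^d(\O_A)$, and Proposition \ref{prop:fields} becomes the identity
\[
\partial_a\,\xi(v)=\bigl(a\ctr(\xi\wedge\omega)\bigr)\big|_X .
\]
If $\xi$ is conormal to $X$ at a smooth point $q$, the right-hand side equals $\xi(a)\,\omega|_X$ at $q$. Choose $\omega$ such that $\omega|_X$ does not vanish at $p$, and divide $v$ by a local section of $\cL$ extending $\omega|_X$. The result satisfies \eqref{eqn:euler}.

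\smallskip
\emph{The case $d=0$.}
By Theorem \ref{thm:DB} and Lemma \ref{lem:J}, $I_1(\Theta)$ is trivial and $X$ is reduced at $\pm p$. Let $1_p$ be a nonzero section of $L^2|_X$ supported at $p$. It is not even, so $w=\delta(1_p)\ne0$.

The largest submodule of $\M/\M'$ supported at $p$ has as its cohomology a mixed Hodge structure with $F^{g-1}=\C\cdot1_p$. Let $U$ be its image in $H^1$ under the connecting map. Proposition \ref{prop:fields} gives $v$ such that $\partial_a\xi(v)-\xi(a)1_p$ extends to a section of $L^2$, and is therefore even. Comparing values at $p$ and $-p$ gives $\partial_a\xi(v)(p)=\frac12\xi(a)1_p$. So a multiple of $v$ satisfies \eqref{eqn:euler}.

\smallskip
\emph{Conclusion.}
A vector field satisfying \eqref{eqn:euler} is linearizable, by Poincar\'e's theorem with parameters. (See also \cite{BLM}, whose proof applies to holomorphic germs.) Thus there are coordinates $(x_1,\dots,x_d,y_1,\dots,y_c)$ with $X=\{y=0\}$ and $\nu=\sum y_i\partial_{y_i}$. The ideal $(\vartheta)$ is preserved by $\nu$. It is therefore generated by the initial form $f(x;y)$ of $\vartheta$, which is homogeneous of some degree $m$ in $y$. This proves (1).

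The class of $f^{-2}$ in $\M/\M'$ is nonzero, and is killed by all the $y_i$. Since
\[
\sum\nolimits_i\partial_{y_i}\bigl(y_if^{-2}\bigr)=(c-2m)f^{-2},
\]
we get $c=2m$. In particular $m\ge3$.

We have $\me>2$ on $\Theta\smallsetminus X$. By (1), the same holds for the projectivized normal cone over a dense open subset of $X$. The minimal exponent does not drop on restriction to a general fiber, by \cite[\S13]{MP2} and \cite[Corollary C]{MP3}. So the fiber over $p$ is $1$-rational. Finally, \cite[Theorem A]{Pa} says that a hypersurface of degree $m\ge3$ in $\PP^{c-1}$ with $\me>c/m$ is GIT stable.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $d=0$, Proposition \ref{prop:cone} gives the second assertion of the theorem. We assume $d\ge1$ and derive a contradiction. Write $c=2m$, with $m\ge3$.

Let $X^\circ$ be the locus where $X$ is a local complete intersection, and let $N$ be its normal bundle. Then $\det N=\omega_X=L^2\otimes\eta$ on $X^\circ$. The sheaves $\J^k/\J^{k+1}$ are locally free on the reduced scheme $X^\circ$, so $\vartheta$ lies in $\J^m$ there. Its initial form is a section
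\[
f\in H^0(X^\circ,\operatorname{Sym}^mN^\vee\otimes L).
\]

If $d=1$, put $S=X$. If $d\ge2$, let $S$ be the surface cut out on $X$ by $d-2$ general members of $|3\Theta|$. By Lemma \ref{lem:lci}, $S\subseteq X^\circ$.

An $\mathrm{SL}_c$-invariant polynomial of degree $4k$, evaluated on $f$, gives a section of $L^{4k}\otimes(\det N)^{-2k}\simeq\O$. It is therefore constant on each component of $S$. At a general point of such a component, $f$ is stable by Proposition \ref{prop:cone}. The fiber of a GIT quotient through a stable point is a single orbit. Thus \emph{along each component of $S$, the forms $f_q$ are all nonzero and projectively equivalent to one stable form.}

\medskip
\noindent
\emph{The case $d\ge2$.}
A stable form has finite stabilizer in $\mathrm{PGL}_c$. So $\PP(N)$ becomes trivial on a finite \'etale cover of each component of $S$. Numerically on $S$ we therefore have
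\[
c_1(N)=2\theta,\qquad\ch_2(N)=\frac{c_1(N)^2}{2c}=\frac{2\theta^2}{c},
\]
and hence
\[
\exp(\theta)\operatorname{td}(N)^{-1}=1+\frac{\ch_2(N)}{12}=1+\frac{\theta^2}{6c}.
\]
Apply Grothendieck--Riemann--Roch to the regular embedding of $S$ in the intersection of the $d-2$ divisors. It gives
\[
\int_A\ch_{c+2}(L|_X)\cdot\theta^{d-2}=\frac1{6c}\int_X\theta^d .
\]
By Theorem \ref{thm:structure}(3), this says that $(c+1)(c+2)=6c$. Thus $c\le2$, a contradiction.

\medskip
\noindent
\emph{The case $d=1$.}
Now $g=2m+1\ge7$, and $X$ has degree $2g$ and arithmetic genus $2g+1$. The curve $X$ is irreducible. Otherwise one of its components would have degree at most $g$, and $A$ would be a Jacobian by the Matsusaka--Ran criterion \cite{Ra}, contrary to $\dim\Sing(\Theta)\le g-5$.

The sections $\partial_{a_1}\cdots\partial_{a_m}\vartheta|_X$, for $a_i\in\ft$, generate $L|_X$, because $f$ vanishes nowhere. They all have the same parity under $\iota$. They therefore define a morphism
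\[
\phi\colon\Gamma=X/\iota\longrightarrow\PP^n
\]
with nondegenerate image, such that $\deg\phi^*\O(1)=g$.

Take $a_i$ tangent to $X$ at a general point $q_i$. The tangent lines span $\ft$, so the corresponding section is nonzero. It vanishes at each $q_i$, since $a_i$ maps to zero in $N_{q_i}$. Hence $n\ge m$.

Since $g=2m+1$ is odd and less than $3m$, the map $\phi$ is birational onto its image. Castelnuovo's bound, which holds for the arithmetic genus of an integral curve \cite{Ha}, gives
\begin{equation}\label{eqn:castelnuovo}
p_a(\Gamma)\le m+3<g+1 .
\end{equation}
On the other hand, $p_a(\Gamma)$ is the dimension of the $\iota$-invariant part of $H^0(\omega_X)$. By Proposition \ref{prop:cone}(3), the $\sigma$-anti-invariant part is $\ft^*$, of dimension $g$. If $t=0$, then $\sigma=\iota$ and $p_a(\Gamma)=g+1$, contradicting \eqref{eqn:castelnuovo}.

So $t\ne0$, and $\tau=\sigma\iota$ is a translation of order two, acting freely on $X$. The $\tau$-invariant forms have dimension $p_a(X/\tau)=g+1$, and they include $\ft^*$. It follows that the $\iota$-invariant forms have dimension $1$. Thus $p_a(\Gamma)=1$, and $h^0(L|_X)\ge g$ by Riemann--Roch on $\Gamma$.

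Comparing tangent spaces, we see that $\widehat A$ is the identity component of the $\sigma$-anti-invariant subgroup of $\Pic(X)$. Consider the line bundles
\[
\O_X\Bigl(\sum_{i=1}^{g-5}(x_i-\sigma x_i)\Bigr),\qquad x_i\in X_{\mathrm{reg}}.
\]
They form a connected family, which contains $\O_X$ because $g-5$ is even. So they lie in $\widehat A$. The map $x\mapsto\O_X(x-\sigma x)$ is nonconstant, since $X$ has anti-invariant forms. By \eqref{eqn:sum} the family has dimension $g-5$. Twisting by $L$, we obtain a subvariety $B\subset A$ of dimension $g-5$ such that
\[
h^0(\O_X(\Theta_b))\ge g-(g-5)=5\qquad\text{for all }b\in B.
\]

We claim that $X-b\subseteq\Sing(\Theta)$ for $b\in B$. For $a$ near $b$, the cohomology of $\O_X(\Theta_a)$ is computed by a square matrix $Z(a)$ of size at least $5$, with $Z(b)=0$. Outside $V(X)$, which has codimension at least two, this matrix has corank one.

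The section $\vartheta_a|_X$ gives a vector $\mathbf p(a)$ in the kernel of $Z(a)$. The section $\sigma^*\vartheta_a|_X$ of $\omega_X(-\Theta_a)$ gives a vector $\mathbf p'(a)$ in the kernel of its transpose. Neither vanishes outside $V(X)$. Hence the adjugate of $Z$ is a unit times the matrix $(p_ip'_j)$.

The adjugate vanishes at $b$ to order at least $4$. So $\mathbf p$ or $\mathbf p'$ vanishes there to order at least $2$. In either case, for every $x\in X$ the function $a\mapsto\vartheta(x-a)$ vanishes at $b$ to order at least $2$. This proves the claim.

By \eqref{eqn:sum} we conclude that $\dim\Sing(\Theta)\ge\dim(X-B)=g-4$. This contradiction completes the proof. \qed

\begin{thebibliography}{MOPW}

\bibitem[AM]{AM}
A.~Andreotti and A.~Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa \textbf{21} (1967), 189--238.

\bibitem[BLM]{BLM}
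H.~Bursztyn, H.~Lima, and E.~Meinrenken, \emph{Splitting theorems for Poisson and related structures}, J. reine angew. Math. \textbf{754} (2019), 281--312.

\bibitem[Ca]{Ca}
S.~Casalaina-Martin, \emph{Singularities of theta divisors in algebraic geometry}, Contemp. Math. \textbf{465} (2008), 25--43.

\bibitem[Ch]{Ch}
Y.~Chen, \emph{Generic vanishing subschemes of codimension three}, preprint arXiv:2609.15391.

\bibitem[De]{De}
O.~Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. reine angew. Math. \textbf{467} (1995), 187--197.

\bibitem[EL]{EL}
L.~Ein and R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. \textbf{10} (1997), 243--258.

\bibitem[FL]{FL}
R.~Friedman and R.~Laza, \emph{Higher Du Bois and higher rational singularities}, with an appendix by M.~Saito, Duke Math. J. \textbf{173} (2024).

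\bibitem[Ha]{Ha}
J.~Harris, \emph{Curves in projective space}, with the collaboration of D.~Eisenbud, Presses de l'Universit\'e de Montr\'eal, 1982.

\bibitem[HJ]{HJ}
S.~Huang and Z.~Jiang, \emph{GV-subschemes and hyperelliptic Jacobians}, preprint arXiv:2611.15799.

\bibitem[JKSY]{JKSY}
S.-J.~Jung, I.-K.~Kim, M.~Saito, and Y.~Yoon, \emph{Higher Du Bois singularities of hypersurfaces}, Proc. Lond. Math. Soc. \textbf{125} (2022), 543--567.

\bibitem[Ko]{Ko}
J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton Univ. Press, 1995.

\bibitem[KW]{KW}
T.~Kr\"amer and R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015), 531--568.

\bibitem[MeP]{MeP}
F.~Meng and M.~Popa, \emph{Generic vanishing and singularities of theta divisors}, preprint arXiv:2611.24361.

\bibitem[MOPW]{MOPW}
M.~Musta\c t\u a, S.~Olano, M.~Popa, and J.~Witaszek, \emph{The Du Bois complex of a hypersurface and the minimal exponent}, Duke Math. J. \textbf{172} (2023), 1411--1436.

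\bibitem[MP1]{MP1}
M.~Musta\c t\u a and M.~Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. \textbf{262} (2019), no.~1268.

\bibitem[MP2]{MP2}
M.~Musta\c t\u a and M.~Popa, \emph{Hodge ideals for $\Q$-divisors: birational approach}, J. \'Ec. polytech. Math. \textbf{6} (2019), 283--328.

\bibitem[MP3]{MP3}
M.~Musta\c t\u a and M.~Popa, \emph{Hodge ideals for $\Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020), e19.

\bibitem[MP4]{MP4}
M.~Musta\c t\u a and M.~Popa, \emph{On $k$-rational and $k$-Du Bois local complete intersections}, Algebr. Geom. \textbf{12} (2025).

\bibitem[Ol]{Ol}
S.~Olano, \emph{Weighted Hodge ideals of reduced divisors}, arXiv:2208.03271.

\bibitem[PP]{PP}
G.~Pareschi and M.~Popa, \emph{Generic vanishing and minimal cohomology classes on abelian varieties}, Math. Ann. \textbf{340} (2008), 209--222.

\bibitem[PPS]{PPS}
G.~Pareschi, M.~Popa, and C.~Schnell, \emph{Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds}, Geom. Topol. \textbf{21} (2017), 2419--2460.

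\bibitem[Pa]{Pa}
S.~G.~Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, preprint arXiv:2510.14352.

\bibitem[Ra]{Ra}
Z.~Ran, \emph{On subvarieties of abelian varieties}, Invent. Math. \textbf{62} (1981), 459--479.

\bibitem[Sa1]{Sa1}
M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988), 849--995.

\bibitem[Sa2]{Sa2}
M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990), 221--333.

\bibitem[Sc]{Sc}
C.~Schnell, \emph{Holonomic D-modules on abelian varieties}, Publ. Math. IH\'ES \textbf{121} (2015), 1--55.

\bibitem[SY]{SY}
C.~Schnell and R.~Yang, \emph{Higher multiplier ideals}, J. reine angew. Math. \textbf{832} (2026), 153--197.

\bibitem[Sch]{Sch}
S.~Schreieder, \emph{Decomposable theta divisors and generic vanishing}, Int. Math. Res. Not. IMRN (2017), no.~16, 4984--5009.

\end{thebibliography}
\end{document}
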